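\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ZN}{\mathbb Z_N}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\T}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sz}{\mathsf z}
\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
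\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[The sharp Poisson threshold for random band matrices]{The sharp Poisson threshold for one-dimensional random band matrices with general entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an $N\times N$ real symmetric block band matrix of bandwidth $W\ge(\log N)^{10}$ whose entries have an arbitrary centered subgaussian law, for instance the Bernoulli law. We prove that the eigenvalue process at a fixed bulk energy converges to the Poisson process with semicircle intensity if and only if $W^2/N\to0$. Poisson convergence was previously known for Gaussian entries when $W^2\log N/N\to0$, by a theorem of Fan and Zou. We also prove that the bulk eigenvectors are localized on $O(W^2\log N)$ sites. The proof uses no regularity of the entry law. It reveals the matrix row by row, replaces the missing rows by an absorbing boundary, and shows that the resulting resolvent is a martingale to high accuracy.
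\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The entries of a random band matrix are independent up to symmetry and vanish at distances much larger than $W$ from the diagonal. Numerical experiments \cite{CMI} and a sigma-model computation \cite{FM} suggest that, in one dimension, the bulk spectrum depends on $W$ and the dimension $N$ only through $W^2/N$. If this ratio is small, eigenvectors should be localized and eigenvalues should form a Poisson process. If it is large, one expects extended eigenvectors and Wigner--Dyson statistics. The law of the entries should play no role.

The prototype for the first regime is the Anderson model, where Poisson statistics were proved by Molchanov \cite{Mol} and Minami \cite{Min}. Minami's argument averages over single values of the potential, and so requires a bounded density. Singular laws need other methods even in one dimension; see \cite{CKM} for localization and \cite{Han} for eigenvalue statistics.

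For band matrices with $W\ge N^{1/2+\varepsilon}$, delocalization and bulk universality were proved by Yau and Yin \cite{YY} for a Gaussian block model, and by Erd\H os and Riabov \cite{ER} for general entry laws and variance profiles. On the localized side, the works \cite{Sch,PSSS,CS,CPSS} were followed by Drogin's proof \cite{Dro} of exponential decay on the scale $W^2$, with a prefactor polynomial in $W$. Drogin assumes a positive density whose logarithm has bounded second derivative, and leaves Bernoulli entries as an open question. See \cite{Dro2,Yin} for the block Anderson model.

Eigenvalue statistics in the localized regime were studied in \cite{BH} for fixed $W$ and in \cite{HK} for small powers of $N$. The closest result to ours is that of Fan and Zou \cite{FZ}, who proved Poisson convergence for the real Gaussian block model when $W^2\log N/N\to0$. They asked what happens closer to $W=\sqrt N$, and what happens for other entry laws, in particular the Bernoulli law. Ghosal and Remy \cite{GR} then constructed the limit of the complex Gaussian block model as $N/W^2\to\tau\in(0,\infty)$, and showed that this limit tends to a Poisson process as $\tau\to\infty$. Their proof uses unitary invariance. As they point out, the iterated limit does not cover an arbitrary sequence with $N/W^2\to\infty$.

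Here we remove both the logarithm and the Gaussian assumption from the theorem of \cite{FZ}, and show that the resulting condition $W^2/N\to0$ is necessary (Theorem \ref{thm:main}). The only other restriction on the bandwidth is $W\ge(\log N)^{10}$. Some logarithmic lower bound is unavoidable for Bernoulli entries, and none is needed for Gaussian entries. The method also gives eigenvector localization for singular laws (Theorem \ref{thm:loc}).

\subsection{Main ideas}
We reveal $H$ one row at a time and replace the unrevealed rows by their semicircular self-energy. This puts an absorbing potential on the boundary of the revealed region. Let $R$ be the corresponding resolvent. The proof has four steps.
\begin{enumerate}
\item Near the absorbing boundary, $R$ is bounded and obeys a local law, even at real energies and however long the revealed region is.
\item A new row changes $R_{xx}$ by about $W^{-1}\im R_{xx}$, but the mean change is only $O(W^{-9/4}\im R_{xx})$. This identifies the density of states. The main part of the change has rank one, which gives a Minami estimate.
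\item At a real energy, $\im R_{xx}$ is the flux from $x$ into the boundary. It is nearly a positive martingale, with relative variance of order $W^{-2}$ per row. Hence it decays like $e^{-ct/W^2}$ after $t$ rows, with no polynomial prefactor.
\item When the last block of the ring is revealed, the absorption can be lowered to $k_0/W$, where $k_0\to\infty$ arbitrarily slowly. What remains is removed using rotation invariance.
\end{enumerate}
The self-energy replacement is a discrete, spatially ordered form of the characteristic flow; see \cite{vSW,YY,ER}. Absorbing boundaries play the role of the leads in the DMPK theory of disordered wires; see \cite{BBD,GR}. Deducing decay from fluctuations and an a priori bound is the strategy of Schenker \cite{Sch}, proposed by Aizenman and sharpened in \cite{Dro}. The division into independent boxes and the use of $2\times2$ determinants are due to Minami \cite{Min}. As in \cite{FZ}, we pass from real to complex energies by the two-constants theorem.

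\medskip
\paragraph{\bf Organization.} Section \ref{sec:model} states the results. Section \ref{sec:prelim} develops the four steps, with two longer proofs deferred to Section \ref{sec:deferred}. The results are proved in Section \ref{sec:proofs}, and Section \ref{sec:open} lists what remains open.

\subsection{Model and main results}\label{sec:model}
Fix real centered subgaussian random variables $\chi$ and $\chi_0$ with $\E\chi^2=1$.

\begin{definition}[Block band matrices]\label{def:model}
Let $N=nW$ with $n\ge4$, and put $s:=1/(3W)$. Divide $\ZN=\mathbb Z/N\mathbb Z$ into $n$ consecutive blocks of $W$ sites. Write $x\sim y$ if $x$ and $y$ lie in the same block or in cyclically adjacent blocks. The real symmetric matrix $H$ has independent entries on and above the diagonal. The entry $H_{xx}$ has the law of $\sqrt s\,\chi_0$. For $x\ne y$, the entry $H_{xy}$ has the law of $\sqrt s\,\chi$ if $x\sim y$, and is zero otherwise.
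\end{definition}

For standard Gaussian $\chi$ and $\chi_0$ this is the model of \cite{FZ}. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, and let $\rho_{\rm sc}(E)=(2\pi)^{-1}\sqrt{4-E^2}$. We write $\Rightarrow$ for convergence in law in the vague topology, and $\mathrm{PPP}(\mu)$ for the Poisson process with intensity $\mu$.

\begin{theorem}[Sharp Poisson threshold]\label{thm:main}
Let $H$ be as in Definition \ref{def:model}, and let $N\to\infty$ with
\begin{equation}\label{eq:W}
W\ge(\log N)^{10}.
\end{equation}
For every fixed $E\in(-2,2)$, the convergence
\[
\xi_N:=\sum_{k=1}^N\delta_{N(\lambda_k-E)}\ \Rightarrow\ \mathrm{PPP}\bigl(\rho_{\rm sc}(E)\,\rd x\bigr)
\]
holds if and only if $W^2/N\to0$.
\end{theorem}

For Gaussian entries, let $\rho_W$ be the limit of the mean eigenvalue density as $N\to\infty$ with $W$ fixed. It is constructed in \cite{FZ}.

\begin{corollary}\label{cor:gauss}
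Let $\chi,\chi_0$ be standard Gaussian, let $n\ge100$ and $W\ge1$, and fix $E\in(-2,2)$. As $N\to\infty$, we have $\sum_k\delta_{N\rho_W(E)(\lambda_k-E)}\Rightarrow\mathrm{PPP}(\rd x)$ if and only if $W^2/N\to0$. In that case every correlation function of this process converges vaguely to $1$.
\end{corollary}

\begin{theorem}[Localization]\label{thm:loc}
Let $H$ be as in Definition \ref{def:model} and assume \eqref{eq:W}. For every compact $\mathcal K\subset(-2,2)$ there is a constant $C$ such that the following holds with probability at least $1-C/N$. For every unit eigenvector $\phi$ of $H$ with eigenvalue in $\mathcal K$, the set $\{x:|\phi(x)|>1/N\}$ has diameter at most $CW^2\log N$.
\end{theorem}

\begin{remark}\label{rem:log}
Only the exponent in \eqref{eq:W} can be improved. Let $\chi,\chi_0$ be uniform signs. Two given rows in the same block coincide with probability $2^{-3W}$, and these events are independent for pairwise nonadjacent blocks. If $W\le\frac14\log_2N$, the multiplicity of the eigenvalue $0$ therefore tends to infinity in probability. There is then no Poisson limit at $E=0$.
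\end{remark}

\section{Preliminaries}\label{sec:prelim}

Throughout, \eqref{eq:W} holds, $N$ is large, and $E$ lies in a fixed compact set $\mathcal K\subset(-2,2)$. Constants $c,C>0$ depend only on $\mathcal K,\chi,\chi_0$. We put
\[
m:=\tfrac12\bigl(-E+\ii\sqrt{4-E^2}\bigr),\qquad\text{so that}\qquad |m|=1,\quad E+m+m^{-1}=0,\quad \im m=\pi\rho_{\rm sc}(E)\ge c.
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-D})$ for every fixed $D$, uniformly in its deterministic parameters. By \eqref{eq:W}, a failure probability $C\exp(-cW^{1/8})$ is sufficient. We write $P_I$ for the coordinate projection onto $I$, and $H_I$ for the principal submatrix on $I$. The operator, Hilbert--Schmidt, trace and subexponential norms are $\|\cdot\|$, $\|\cdot\|_\HS$, $\|\cdot\|_1$ and $\|\cdot\|_{\psi_1}$.

We use three standard concentration bounds; see \cite{RV,Ver}. First, $\|H\|\le C$ w.o.p., because each block has bounded norm with probability $1-Ce^{-cW}$. Second, if $\bchi$ is a vector of independent copies of $\chi$, the Hanson--Wright inequality states that
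\[
\P\bigl(|\bchi^\T K\bchi-\Tr K|>t\bigr)\le C\exp\bigl(-c\min\{t^2/\|K\|_\HS^2,\ t/\|K\|\}\bigr).
\]
Third, suppose the increments of a martingale have conditional $\psi_1$ norms at most $a_i$. By Bernstein's inequality, its maximal displacement exceeds $t$ with probability at most $C\exp(-c\min\{t^2/\sum a_i^2,\ t/\max a_i\})$. We also need the identity
\begin{equation}\label{eq:cov}
\E(\bchi^\T A\bchi-\Tr A)(\bchi^\T B\bchi-\Tr B)=2\Tr AB+(\E\chi^4-3)\sum_xA_{xx}B_{xx}
\end{equation}
for complex symmetric $A$ and $B$.

\subsection{A priori estimates}
For $\Lambda\subseteq\ZN$, define a diagonal matrix $\Sigma^\Lambda$ and a resolvent on $\Lambda$ by
\[
\Sigma^\Lambda_{xx}:=ms\,\#\{y\notin\Lambda:y\sim x\},\qquad R^\Lambda(z):=(H_\Lambda-z-\Sigma^\Lambda)^{-1}.
\]
The spectral parameter ranges over
\[
\mathbf S:=\{z:\ \eta:=\im z\ge0,\ |z-E|\le W^{-7/8}\}.
\]
We remove from $\mathbf S$ the countably many real numbers that are, with positive probability, eigenvalues of a principal submatrix of $H$. Then $R^\Lambda(z)$ exists almost surely, since a kernel vector would vanish on the support of $\Sigma^\Lambda$ and be an eigenvector of $H_\Lambda$.

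Any resolvent $R=(H_\Lambda-z-\Sigma)^{-1}$ with $\Sigma$ diagonal and $\im\Sigma\ge0$ is complex symmetric and satisfies the Ward identity
\begin{equation}\label{eq:ward}
\im R=R^*(\eta+\im\Sigma)R.
\end{equation}
For a real vector $v$, put $Y_v:=\im v^\T Rv\ge0$, and write $Y_x$ when $v=e_x$. If $\im\Sigma\ge\gamma$ on $I$ and $P=P_I$, then \eqref{eq:ward} gives
\begin{equation}\label{eq:ward2}
\gamma\|PRv\|^2\le Y_v,\qquad\gamma\|PRP\|\le1,\qquad\gamma\|PRP\|_\HS^2\le\im\Tr PR.
\end{equation}

We first describe the effect of one new row. Let $R$ be a deterministic invertible complex symmetric matrix on $\Lambda$. Let $I\subseteq\Lambda$, $P=P_I$ and $\sR=PRP$. Let $y$ be a new site, with independent entries $h=\sqrt s\,\bchi\in\R^I$ and $h_0=\sqrt s\,\chi_0$. For $a,\zeta\in\C$ with $\frac12\le|a|\le2$, define
\begin{gather*}
R':=\begin{pmatrix}R^{-1}+asP&h\\h^\T&h_0-\zeta+as\end{pmatrix}^{-1},\qquad\sigma:=\zeta+a^{-1}+s\Tr\sR,\\
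\wt R:=(R^{-1}+asP)^{-1},\qquad Z:=h^\T\wt Rh-s\Tr P\wt R-h_0,\qquad\Omega:=\{|Z|\le1/8\}.
\end{gather*}
Thus the new row replaces an amount $as$ of self-energy. The number $\sigma$ is the error in the self-consistent equation for $a$ at the site $y$.

\begin{lemma}[One row]\label{lem:row}
Suppose that $s+s\|\sR\|+s^2\|\sR\|_\HS^2+|\sigma|^2\le\beta$, where $\beta$ is at most a small constant. Then $\P(\Omega^c)\le Ce^{-c/\beta}$. For a symmetric matrix $M$ on $\Lambda\cup\{y\}$, put
\[
K:=sPRM_{\Lambda\Lambda}RP,\qquad p:=\sqrt s\,PRM_{\Lambda y},\qquad\mathsf n:=\|K\|_1+|M_{yy}|.
\]
On $\Omega$ we have
\[
\Tr M(R'-R\oplus a)=a^2\sigma(\Tr K+M_{yy})+\Delta^\circ,
\]
where $\Delta^\circ$, extended by zero off $\Omega$, satisfies
\[
|\E\Delta^\circ|\le C\bigl(\beta\mathsf n+\sqrt\beta\,\|p\|\bigr),\qquad\|\Delta^\circ\|_{\psi_1}\le C\bigl(\|K\|_\HS+\|p\|+\sqrt\beta\,\mathsf n\bigr).
\]
\end{lemma}

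\begin{proof}
We have $P\wt R=(1+as\sR)^{-1}PR$. Replacing $R$ by $\wt R$ in $\sR$, $K$ or $p$ therefore causes a relative error $O(\beta)$ in each norm. We mark this replacement by a tilde. The Schur complement formula gives
\begin{equation}\label{eq:schur}
R'-R\oplus a=\theta\,(e_y-\wt Rh)(e_y-\wt Rh)^\T-ae_ye_y^\T-as\wt RPR,\qquad\theta=\frac{a}{1-a(\wt\sigma+Z)},
\end{equation}
where $\wt\sigma=\sigma-as-as^2\Tr\wt\sR\sR=\sigma+O(\beta)$. The Hanson--Wright inequality gives $\|Z\|_{\psi_1}\le C\sqrt\beta$ and the bound on $\P(\Omega^c)$. On $\Omega$ we have $\theta=a+a^2(\sigma+Z)+O(\beta+|Z|^2)$, and
\[
\Tr M(R'-R\oplus a)=(\theta-a)(\Tr K+M_{yy})+\theta Q+O(\beta\mathsf n),\qquad Q:=\bchi^\T\wt K\bchi-\Tr\wt K-2\wt p^\T\bchi .
\]
The variables $Z$ and $Q$ are centered, and $\|Q\|_{\psi_1}\le C(\|K\|_\HS+\|p\|)$. Using \eqref{eq:cov} for the quadratic part of $Q$ and Cauchy--Schwarz for the linear part, we get $|\E ZQ|\le C(\beta\|K\|_1+\sqrt\beta\|p\|)$. The claims follow, since inserting $\mathbf 1_\Omega$ in these expectations causes errors that are exponentially small in $1/\beta$.
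\end{proof}

An \emph{arc} is a union of at most $n-1$ consecutive blocks. Let $\Lambda_0$ be a possibly empty arc of at most $n-2$ blocks. Let $I_0$ be its last block, let $J$ be the next block to the right, and let $J_\ell$ consist of the first $\ell$ sites of $J$, where $0\le\ell\le W$. We call $\Lambda_\ell:=\Lambda_0\cup J_\ell$ a \emph{partial arc}, and use the notation
\[
R=R^{\Lambda_\ell},\qquad I=I_0\cup J_\ell,\qquad P=P_I,\qquad\sR=PRP,\qquad g_v=PRv .
\]
The passage from $\Lambda_\ell$ to $\Lambda_{\ell+1}$ is an instance of Lemma \ref{lem:row}, with
\[
a=m,\qquad\zeta=z+\Sigma^{\Lambda_\ell}_{yy},\qquad\sigma=z-E+s\Tr P(R-m).
\]
Put $\Psi:=W^{-3/8}$ and $q:=\lceil\log^2W\rceil$. A vector supported in $\Lambda_0$ is \emph{remote} if it vanishes on the last $q$ blocks of $\Lambda_0$. A site $x$ is remote if $e_x$ is. By reflection, everything below also applies to arcs that grow to the left.

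\begin{lemma}[Local law at the boundary]\label{lem:law}
Fix $z\in\mathbf S$, a partial arc $\Lambda_\ell$, and real vectors $v,w$ supported in $\Lambda_0$. Let a superscript $0$ denote the value at $\ell=0$. The following hold w.o.p.
\begin{enumerate}
\item[(i)] $\|\sR\|\le C$, $\ \max_{x\in I}|R_{xx}-m|\le C\Psi$, and $|s\Tr P_{I_0}(R-m)|+|s\Tr P_{J_\ell}(R-m)|\le CW^{-7/8}$.
\item[(ii)] $|v^\T Rw-v^\T R^0w|\le C\Psi(Y_v^0Y_w^0)^{1/2}$ and $c\|g_v^0\|\le\|g_v\|\le C\|g_v^0\|$. In particular, $\|g_v\|^2\le CY_v$.
\item[(iii)] If $v$ and $w$ are remote, then
\[
|g_v^\T g_w|+|g_v^\T\sR g_w|\le C\Psi(Y_vY_w)^{1/2},\qquad\|g_v\|_\infty+W^{-1/2}\Bigl|\sum_xg_v(x)\Bigr|\le C\Psi Y_v^{1/2}.
\]
\end{enumerate}
\end{lemma}

The proof is in Section \ref{sec:deferred}. The products in (iii) contain no complex conjugate, which is why they can be much smaller than $\|g_v\|\|g_w\|$. This cancellation makes the drift of $R$ smaller than its variance.

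\begin{lemma}[Martingale property]\label{lem:mart}
Let $\ell<W$ and let $v,w$ be remote. Suppose that (i)--(iii) hold for all pairs taken from $\{v,w\}$. Let $\E_y$ be the expectation over the next row. Put $\Delta_{vw}:=(v^\T R'w-v^\T Rw)\mathbf 1_\Omega$ and $\cY:=(Y_vY_w)^{1/2}$. Then
\begin{align}
|\E_y\Delta_{vw}|&\le Cs^2W^{-1/4}\cY,\label{eq:drift}\\
\bigl(\E_y|\Delta_{vw}-m(h^\T g_v)(h^\T g_w)|^4\bigr)^{1/4}&\le CsW^{-1/4}\cY,\label{eq:rankone}\\
\E_y(\im\Delta_{vv})^2&\ge s^2\|g_v\|^4-Cs^2W^{-1/4}Y_v^2,\label{eq:var}\\
\E_y|\Delta_{vw}|^2&\ge s^2\|g_v\|^2\|g_w\|^2-Cs^2W^{-1/4}\cY^2.\label{eq:var2}
\end{align}
\end{lemma}

\begin{proof}
If $Y_v=0$, then $g_v=0$ and $\Delta_{vw}=0$. So we may normalize $Y_v=Y_w=1$. Lemma \ref{lem:row} applies with $\beta=Cs$. The quantities $\wt g_v,\wt g_w,\wt\sR$ differ from $g_v,g_w,\sR$ by $O(s)$ in norm, so they obey the same bounds. Put $\Xi:=(h^\T\wt g_v)(h^\T\wt g_w)$, whose $L^p$ norms are $O(s)$. By \eqref{eq:schur} and (iii), on $\Omega$ we have
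\[
\Delta_{vw}=\theta\,\Xi-ms\,\wt g_v^\T(1+ms\sR)\wt g_w=\theta\,\Xi-m\,\E_y\Xi+O(s^2\Psi),\qquad\E_y\Xi=s\,\wt g_v^\T\wt g_w=O(s\Psi).
\]
This gives \eqref{eq:rankone}.

For \eqref{eq:drift}, recall that $|\wt\sigma|\le CW^{-7/8}$ and expand
\[
\theta=m+m^2\wt\sigma+m^2Z+m^3Z^2+O\bigl(|\wt\sigma|^2+|\wt\sigma Z|+|Z|^3\bigr).
\]
The remainder contributes $O(s^2\Psi)$ to $\E_y\Delta_{vw}$. The term $m^2\wt\sigma$ contributes $O(W^{-7/8}s\Psi)=O(s^2W^{-1/4})$. By \eqref{eq:cov}, (i) and (iii),
\[
\E_yZ\,\Xi=s^2\Bigl(2\wt g_v^\T\wt\sR\wt g_w+(\E\chi^4-3)\sum_x\wt\sR_{xx}\wt g_v(x)\wt g_w(x)\Bigr)=O(s^2\Psi).
\]
For the term $Z^2$, expanding the square gives, for distinct $x,x'\in I$,
\[
s^{-2}\,\E_yZ^2\bchi_x\bchi_{x'}=(\E\chi^3)^2\bigl(2\wt\sR_{xx}\wt\sR_{x'x'}+4\wt\sR_{xx'}^2\bigr)+4(\E\chi^4-1)\wt\sR_{xx'}(\wt\sR_{xx}+\wt\sR_{x'x'})+8\sum_{u\ne x,x'}\wt\sR_{xu}\wt\sR_{ux'}.
\]
Similarly, $\E_yZ^2\bchi_x^2=\E_yZ^2+O(s^2)$. The entrywise square of $\wt\sR$ has norm at most $\|\wt\sR\|^2$. Hence, with $\mathsf d:=(\wt\sR_{xx})_{x\in I}$ and an error in operator norm,
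\[
\E_yZ^2\bchi\bchi^\T=(\E_yZ^2)\,\mathrm{Id}+2s^2(\E\chi^3)^2\,\mathsf d\mathsf d^\T+O(s^2).
\]
By (i) and (iii), $|\mathsf d^\T\wt g_v|+|\mathsf d^\T\wt g_w|\le C\Psi\sqrt W$. Therefore $\E_yZ^2\Xi=O(s^2\Psi)$, and \eqref{eq:drift} follows.

Finally, \eqref{eq:cov} and (iii) give
\[
\E_y|h^\T g_v|^2|h^\T g_w|^2=s^2\bigl(\|g_v\|^2\|g_w\|^2+|g_v^*g_w|^2+O(\Psi^2)\bigr),\qquad\E_y(h^\T g_v)^4=O(s^2\Psi^2).
\]
Together with \eqref{eq:rankone} and the identity $2(\im u)^2=|u|^2-\re u^2$, these prove \eqref{eq:var} and \eqref{eq:var2}.
\end{proof}

\subsection{Density of states}
The next lemma takes the place of the Wegner and Minami estimates. When $\eta\ge N^{-10}$, all resolvents have norm at most $N^{10}$. Events of probability $O(N^{-D})$ can then be ignored in expectations, and we do so without comment.

\begin{lemma}\label{lem:dos}
Let $z\in\mathbf S$ with $\eta\ge N^{-10}$, and let $\Lambda$ be a partial arc with $|\Lambda|\le W^{9/4}$. Put $R=R^\Lambda(z)$ and $\varepsilon:=W^{-1/4}(1+|\Lambda|/W^2)$. Then
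\[
\max_{x\in\Lambda}|\E R_{xx}-m|\le C\varepsilon,\qquad\E\bigl[(\Tr\im R)^2-\Tr(\im R)^2\bigr]\le C|\Lambda|^2+C\varepsilon|\Lambda|/\eta .
\]
\end{lemma}

\begin{proof}
Reveal $\Lambda$ from left to right, and let $R_t$ be the resolvent after $t$ sites. From the time a site $x$ is revealed until it becomes remote, Lemma \ref{lem:law}(i),(ii) give w.o.p.
\begin{equation}\label{eq:young}
|(R_t)_{xx}-m|\le Cq\Psi\le W^{-1/4}.
\end{equation}
By \eqref{eq:drift}, each later row changes $\E(R_t)_{xx}$ by at most $Cs^2W^{-1/4}\E\im(R_t)_{xx}$. Gronwall's inequality gives the first claim, at every time $t$.

For distinct revealed sites $x,x'$, let $d_t(x,x')$ be the determinant of the restriction of $\im R_t$ to $\{x,x'\}$. It is at most $Y_xY_{x'}$. Until both sites are remote, \eqref{eq:young} applies to one of them, so $\E d_t(x,x')\le C$. At later times, the increment of $d_t$ on $\Omega$ is
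\[
Y_x\im\Delta_{x'x'}+Y_{x'}\im\Delta_{xx}-2\im R_{xx'}\im\Delta_{xx'}+\det\im\begin{pmatrix}\Delta_{xx}&\Delta_{xx'}\\\Delta_{xx'}&\Delta_{x'x'}\end{pmatrix}.
\]
The first three terms have conditional mean $O(s^2W^{-1/4}Y_xY_{x'})$ by \eqref{eq:drift}. By \eqref{eq:rankone}, up to an error of the same size we may replace the matrix in the last term by $uu^\T$, where $u=\sqrt m\,(h^\T g_x,h^\T g_{x'})^\T$. Now
\[
\det\im(uu^\T)=-(\im u_1\bar u_2)^2\le0 .
\]
So the increment has conditional mean at most $Cs^2W^{-1/4}Y_xY_{x'}$.

Put $\mathcal D_t:=\sum_{x\ne x'}\E d_t(x,x')=\E[(\Tr\im R_t)^2-\Tr(\im R_t)^2]$. Since $\Tr(\im R_t)^2\le\eta^{-1}\Tr\im R_t$, we have $\sum_{x,x'}\E Y_xY_{x'}\le\mathcal D_t+C|\Lambda|/\eta$. Therefore
\[
\mathcal D_t\le C|\Lambda|^2+Cs^2W^{-1/4}\sum_{t'<t}\bigl(\mathcal D_{t'}+|\Lambda|/\eta\bigr),
\]
and Gronwall's inequality gives the second claim.
\end{proof}

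\subsection{Decay and comparison estimates}
Starting from an arc $\Lambda^0$, attach blocks alternately on the right and on the left. Let $\Lambda^j$ be the arc reached after $j$ pairs of blocks, and let $\Lambda^*$ be the final arc, which has $n-1$ blocks. We write $Y_v(\Lambda)=\im v^\T R^\Lambda v$.

\begin{lemma}[Decay]\label{lem:decay}
Let $z\in\mathbf S$ be real. Let $v$ be a real vector supported in $\Lambda^0$ that vanishes on its first and last $q$ blocks. For each $j$, with probability at least $1-Ce^{-cj/W}-O(N^{-D})$,
\[
Y_v(\Lambda^j)+\bigl|v^\T R^{\Lambda^*}v-v^\T R^{\Lambda^j}v\bigr|\le Ce^{-cj/W}\,Y_v(\Lambda^0).
\]
\end{lemma}

\begin{proof}
Let $t$ count the attached sites. Let $Y_t$ and $g_t$ be the values of $Y_v$ and $g_v$ at time $t$, where $g_t$ refers to the end that is growing. If $Y_0=0$, the claim follows from Lemma \ref{lem:law}(ii). Otherwise we divide by $Y_0$, and so assume $Y_0=1$. Put $\varrho_t:=\|g_t\|^2/Y_t$.

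We claim that, w.o.p., the sum of $\varrho_t^2$ over each pair of blocks is at least $cW$. Since $z$ is real, \eqref{eq:ward} shows that on an arc $Y_v$ equals $\frac13\im m$ times the sum of the squared norms of $Rv$ on the two end blocks. Fix a small constant $c'>0$. Suppose that the right end carries a share at least $c'$ of this sum. Then $\varrho_t\ge c$ while the right block is revealed, by Lemma \ref{lem:law}(ii). If the share is smaller, the same lemma shows that it is at most $Cc'\le\frac12$ once the right block is complete. Then $\varrho_t\ge c$ while the left block is revealed. This proves the claim.

Apply the inequality $\sqrt{1+u}\le1+u/2-u^2/8+|u|^3$, valid for $u\ge-1$, to the relative increment of $Y_t$. When the estimates of Lemma \ref{lem:law} hold at time $t$, Lemma \ref{lem:mart} gives
\[
\E_y\bigl[\sqrt{Y_{t+1}}\,\mathbf 1_\Omega\bigr]\le\sqrt{Y_t}\,\exp\bigl(-s^2\varrho_t^2/8+Cs^2W^{-1/4}\bigr).
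\]
Hence
\[
\mathcal M_t:=\sqrt{Y_t}\,\exp\Bigl(s^2\sum_{t'<t}\bigl(\varrho_{t'}^2/8-CW^{-1/4}\bigr)\Bigr)
\]
is a nonnegative supermartingale, if we set it to zero after the first failure of those estimates or of $\Omega$. W.o.p.\ there is no failure, and the exponent is at least $c_1t/W^2-1$ for a constant $c_1>0$. Put $t_0:=2jW$. By the maximal inequality, $\sup_t\mathcal M_t\le e^{c_1t_0/(2W^2)}$ with probability at least $1-e^{-c_1j/W}$. On these events,
\[
Y_t\le e^{2-c_1t/W^2}\qquad\text{for all }t\ge t_0 .
\]
Sum the increments $\Delta_{vv}$ from time $t_0$ until this bound, or one of the earlier estimates, fails. By \eqref{eq:drift} and \eqref{eq:rankone}, the sum has second moment at most $Ce^{-2c_1t_0/W^2}$. Chebyshev's inequality completes the proof.
\end{proof}

We next close the ring. Let $J$ be the block missing from $\Lambda^*$, and let $I_0$ now be the union of its two neighbors. Fix an integer $1\le k_0\le W^{1/8}$. For $0\le\ell\le W$, put $k=W+k_0-\ell$ and $P=P_{I_0\cup J_\ell}$, and define
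\[
R_k:=(H_{\Lambda^*\cup J_\ell}-z-mskP)^{-1},\qquad\sigma_k:=z+msk+m^{-1}+s\Tr PR_k .
\]
The passage from $R_k$ to $R_{k-1}$ is an instance of Lemma \ref{lem:row} with $a=m$. By \eqref{eq:ward2}, its hypothesis holds with $\beta=C/k$ whenever $|\sigma_k|\le k^{-1/2}$ and $k$ is large. The last matrix is
\[
R^\sharp:=R_{k_0}=(H-z-\Sigma^\sharp)^{-1},\qquad\Sigma^\sharp:=msk_0P^\sharp,\qquad P^\sharp:=P_{I_0\cup J}.
\]

\begin{lemma}[Closing the ring]\label{lem:close}
Let $z\in\mathbf S$ and let $v$ be a real vector supported in $\Lambda^*$. With probability at least $1-Ck_0^{-1/4}$, the event $\Omega$ occurs at every step, $|\sigma_k|\le Ck^{-3/4}$ for all $k$, and
\[
|v^\T R^\sharp v-v^\T R^{\Lambda^*}v|\le Y_v(\Lambda^*).
\]
\end{lemma}

This proof is also in Section \ref{sec:deferred}. We now pass to traces and complex energies. Let $\Lambda$ be an arc with $|\Lambda|\le W^{9/4}$, let $j\ge q$, and let $\cC\subseteq\Lambda$ avoid the first and last $2j$ blocks of $\Lambda$. Construct $\Lambda^*$ and $R^\sharp$ starting from $\Lambda$. For $\bullet\in\{\Lambda,\sharp\}$, put
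\[
X^\bullet:=N^{-1}\Tr P_\cC R^\bullet,\qquad T^\bullet:=N^{-1}\bigl\|(\im\Sigma^\bullet)^{1/2}R^\bullet P_\cC\bigr\|_\HS^2\le\im X^\bullet .
\]

\begin{lemma}[Comparison]\label{lem:comp}
Let $|z-E|\le\frac12W^{-7/8}$ and $\eta\ge N^{-10}$.
\begin{enumerate}
\item[(a)] With probability at least $1-Ce^{-cj/W}-O(N^{-D})$, we have $T^\Lambda(z)\le Ce^{-cj/W}$.
\item[(b)] With probability at least $1-Ce^{-cj/W}-Ck_0^{-1/4}$, we have $|X^\sharp(z)-X^\Lambda(z)|+T^\sharp(z)\le Ce^{-cj/W}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $j/W$ is large. Put $\epsilon:=e^{-c_2j/W}$ with $c_2$ small. Let $\Lambda^0$ be $\Lambda$ with $j$ blocks removed from each end, so that $\Lambda^j=\Lambda$. Independently of $H$, choose a real energy $E'$ uniformly from $\mathcal I:=[\re z-\eta,\re z+\eta]$, and a vector $v=N^{-1/2}\sum_{x\in\cC}\pm e_x$ with independent uniform signs. The Poisson kernel of $z$ is at least $1/(2\pi\eta)$ on $\mathcal I$. Since $Y_v$ is a nonnegative harmonic function of the energy, Lemma \ref{lem:dos} gives
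\[
\E\,\im v^\T R^{\Lambda^0}(E')v\le\pi N^{-1}\E\im\Tr P_\cC R^{\Lambda^0}(z)\le C .
\]
Apply Markov's inequality and Lemmas \ref{lem:decay} and \ref{lem:close} at the energy $E'$. They show that
\[
\im v^\T R^\Lambda v\le\epsilon/4\qquad\text{and}\qquad|v^\T R^\sharp v-v^\T R^\Lambda v|+\im v^\T R^\sharp v\le\epsilon/4
\]
hold with the probabilities in (a) and (b), respectively.

For any fixed matrix $B$, the quantity $v^\T Bv$ is a quadratic polynomial in the signs, with mean $N^{-1}\Tr P_\cC B$. Its $L^4$ and $L^2$ norms are comparable. By the Paley--Zygmund inequality, $|v^\T Bv|\ge\frac12|N^{-1}\Tr P_\cC B|$ with probability at least $c$. We use this to remove the signs, and Markov's inequality to remove $E'$. After multiplying the failure probabilities by a constant, we find that, respectively,
\begin{equation}\label{eq:realbounds}
T^\Lambda\le\epsilon\qquad\text{and}\qquad|X^\sharp-X^\Lambda|+T^\sharp\le\epsilon
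\end{equation}
on at least half of $\mathcal I$. Such a set has harmonic measure at least $1/7$ as seen from $z$.

With $z$ fixed, consider the functions $\Phi^\bullet(\cdot):=(X^\bullet(\cdot)-\re X^\Lambda(z)+\ii)^{-1}$ on the upper half-plane. Both take values in the closed disc with diameter $[-\ii,0]$. Hence $|\Phi^\sharp-\Phi^\Lambda|$ and $T^\bullet|\Phi^\bullet|^2$ are bounded by $1$. Their logarithms are subharmonic, and they are at most $\epsilon$ where \eqref{eq:realbounds} holds. By the two-constants theorem they are at most $\epsilon^{1/7}$ at $z$. With $\mathsf y:=1+\im X^\Lambda(z)$ and $\mathsf x:=|X^\sharp(z)-X^\Lambda(z)|$, this yields
\[
T^\Lambda(z)\le\epsilon^{1/7}\mathsf y^2,\qquad\mathsf x\le\epsilon^{1/7}\mathsf y(\mathsf y+\mathsf x),\qquad T^\sharp(z)\le\epsilon^{1/7}(\mathsf y+\mathsf x)^2 .
\]
By Lemma \ref{lem:dos}, $\mathsf y\le\epsilon^{-1/28}$ with probability at least $1-C\epsilon^{1/28}$. In that case all three quantities are at most $C\epsilon^{1/14}$.
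\end{proof}

\subsection{Proof of Lemmas \ref{lem:law} and \ref{lem:close}}\label{sec:deferred}

\begin{proof}[Proof of Lemma \ref{lem:law}]
\emph{Step 1: the norm bound.} If $\Lambda_0$ is empty or $\ell\le W/2$, then $\im\Sigma^{\Lambda_\ell}\ge\frac16\im m$ on $I$, and \eqref{eq:ward2} gives $\|\sR\|\le C$. Otherwise, let $\mathsf D$ be the Schur complement onto $I_0$ of the matrix $H_{\Lambda_0}-z-\Sigma^{\Lambda_0\cup J}$ on $\Lambda_0$. Then $\im\mathsf D\le0$, and $\mathsf D=H_{I_0}+\mathsf Q$ with $\mathsf Q$ independent of $H_{I_0}$. With $B=H_{I_0J_\ell}$ and $\mathsf w=ms(W-\ell)$, we have
\[
\sR^{-1}=\begin{pmatrix}\mathsf D-\mathsf w&B\\B^\T&H_{J_\ell}-z-\mathsf w-m/3\end{pmatrix}.
\]
Let $V$ be the span of the right singular vectors of $\mathsf D$ with singular value at most $\sqrt\epsilon$. We claim that for each fixed $\delta_0>0$ and all sufficiently small fixed $\epsilon$, w.o.p.\ $\dim V\le\delta_0W$.

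We follow an argument of Tao and Vu \cite{TV}. Delete $\mathsf p=\lfloor\delta_0W/2\rfloor$ rows of $\mathsf D$. Let $\mathsf h_i$ be the distance from a remaining row $i$ to the span of the other remaining rows. This distance can only decrease if we delete coordinate $i$ and add row $i$ of $\mathsf Q$ to the span. The resulting subspace has codimension at least $\mathsf p-1$ and is independent of row $i$ of $H_{I_0}$. So the Hanson--Wright inequality gives $\mathsf h_i^2\ge s\mathsf p/4$ w.o.p. The inverse squares of the singular values of the reduced matrix sum to $\sum_i\mathsf h_i^{-2}\le CW/\delta_0$. Hence $\dim V\le\mathsf p+C\epsilon W/\delta_0$, which proves the claim.

The matrix $B$ is independent of $\mathsf D$. For a fixed unit vector $\phi$, the variable $\|B^\T\phi\|^2$ has mean $s\ell\ge1/6$. By Bernstein's inequality, $\|B^\T\phi\|\ge1/3$ with probability $1-Ce^{-cW}$. For each fixed mesh, the unit sphere of $V$ has a net with $C^{\delta_0W}$ points. So, if $\delta_0$ is small, w.o.p.\ $\|B^\T\phi\|\ge\|\phi\|/4$ for all $\phi\in V$.

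Suppose now that $\|\sR^{-1}(\phi_1,\phi_2)\|\le\epsilon^2$ for a unit vector $(\phi_1,\phi_2)$. The imaginary part of the quadratic form gives $|\mathsf w|\|\phi_1\|^2+\|\phi_2\|^2\le C\epsilon^2$. Hence $\|\mathsf D\phi_1\|+\|B^\T\phi_1\|\le C\epsilon$. Thus $\phi_1$ is within $C\sqrt\epsilon$ of $V$, has norm close to $1$, and is almost annihilated by $B^\T$. This is impossible for small $\epsilon$. So $\|\sR\|\le\epsilon^{-2}$ w.o.p.

\smallskip
\emph{Step 2: conservation along characteristics.} For a small constant $r$ and $|u_1|,|u_2|\le r$, put
\[
R_\ell(u_1,u_2):=\bigl((R^{\Lambda_\ell})^{-1}-u_1P_{I_0}-u_2P_{J_\ell}\bigr)^{-1}.
\]
By Step 1 and a Neumann series, $\|PR_\ell(u_1,u_2)P\|\le C$. For a vector $v$ on $\Lambda_0\cup J$, put
\[
\|v\|_*:=\|P_{I_0}R^{\Lambda_0}P_{\Lambda_0}v\|+\|P_Jv\|.
\]
The inverses of $R_\ell(u_1,u_2)$ and $R^{\Lambda_0}\oplus\mathrm{Id}_{J_\ell}$ differ by a bounded matrix supported on $I$. The resolvent identity therefore gives
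\begin{equation}\label{eq:star}
\|PR_\ell(u_1,u_2)P_{\Lambda_\ell}v\|\le C\|v\|_* .
\end{equation}
If $v$ is real and supported in $\Lambda_0$, the same identity in the other direction gives $\|v\|_*\le C\|g_v\|$. In that case $\|v\|_*^2=\|g_v^0\|^2\le CY_v^0$ by \eqref{eq:ward2}.

Let $\alpha,\omega_1,\omega_2$ be functions of $H_{\Lambda_0}$ with $|\alpha|\le r$ and $|\omega_i|\le r/2$. Put $a=m+\alpha$. Let $\wh R_\ell$ be the matrix $R_\ell(\omega_1-\alpha s\ell,\omega_2-\alpha s\ell)$, extended by $a\,\mathrm{Id}$ on $J\setminus J_\ell$. Each step of this path lowers the self-energy on $I$ by $as$. It is thus an instance of Lemma \ref{lem:row}, with
\begin{equation}\label{eq:sigma0}
\sigma_\ell=\sigma_0+s\Tr P_{I_0\cup J}(\wh R_\ell-\wh R_0),\qquad\sigma_0=z-E+\omega_2+\mu(\omega_1)+a^{-1}-m^{-1}.
\end{equation}
Here $\mu(u):=s\Tr P_{I_0}(R_0(u,0)-m)$, which is zero if $\Lambda_0$ is empty. We claim that, w.o.p., if $|\sigma_0|\le W^{-3/4}$, then for all $\ell$,
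\begin{align}
|s\Tr P_{I_0}(\wh R_\ell-\wh R_0)|+|s\Tr P_J(\wh R_\ell-\wh R_0)|&\le C(|\sigma_0|+W^{-7/8}),\label{eq:constrace}\\
|v^\T(\wh R_\ell-\wh R_0)w|&\le\Psi\|v\|_*\|w\|_* .\label{eq:consiso}
\end{align}
In \eqref{eq:consiso}, $v$ and $w$ are arbitrary fixed real vectors on $\Lambda_0\cup J$.

Stop the path when the bound on $\|H_{\Lambda_\ell}\|$ or on $\|\sR\|$ fails, when $\Omega$ fails, or when $|\sigma_\ell|>W^{-1/2}$. Until then, Lemma \ref{lem:row} applies with $\beta=Cs$. For $M=sP_{I_0}$ or $M=sP_J$, we have $p=0$, $\mathsf n\le Cs$ and $\|K\|_\HS\le Cs^{3/2}$. By Bernstein's inequality, the left side of \eqref{eq:constrace} is w.o.p.\ at most $Cs\sum_{\ell'<\ell}|\sigma_{\ell'}|+W^{-7/8}$. Together with \eqref{eq:sigma0} and Gronwall's inequality, this proves \eqref{eq:constrace}, and shows that w.o.p.\ the path is never stopped.

For \eqref{eq:consiso}, normalize $\|v\|_*=\|w\|_*=1$ and take $M=\frac12(vw^\T+wv^\T)$. By \eqref{eq:star},
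\[
\|K\|_1\le Cs,\qquad\|p\|\le C\sqrt s\,(|v_y|+|w_y|),\qquad M_{yy}=v_yw_y .
\]
Summed over $y\in J$, the conditional means of the increments are $O(W^{-1/2})$, and their squared $\psi_1$ norms are $O(W^{-1})$. So \eqref{eq:consiso} fails for the stopped path with probability at most $C\exp(-cW^{1/8})$.

\smallskip
\emph{Step 3: contraction.} We prove by induction on the number of blocks of $\Lambda_0$ that, w.o.p.,
\begin{equation}\label{eq:induct}
|\mu(0)|\le C_*W^{-7/8}
\end{equation}
for a suitable constant $C_*$. This is trivial for the empty arc, so assume it for $\Lambda_0$. By \eqref{eq:ward2}, $|\mu'(0)|\le s\|P_{I_0}R^{\Lambda_0}P_{I_0}\|_\HS^2\le1+o(1)$. Since $\mu''$ is bounded, $|\mu'(u)|\le1+Cr$ for $|u|\le r$.

Put $r_1:=r/10$. Fix $\ell$ and $|u_1|,|u_2|\le r_1$, and let $\tau=s\ell\le\frac13$. The path with $\omega_i=u_i+\alpha\tau$ passes through $R_\ell(u_1,u_2)$. It has $\sigma_0=0$ exactly when
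\[
\alpha=\frac1{m^{-2}-\tau}\Bigl(z-E+u_2+\mu(u_1+\alpha\tau)+\frac{\alpha^2}{m^2(m+\alpha)}\Bigr).
\]
Since $|m^{-2}-\tau|\ge\frac23$, the right side maps the disc $|\alpha|\le r$ into itself with Lipschitz constant at most $\frac12+Cr$. So there is a unique solution. It is Lipschitz in $(u_1,u_2)$ and satisfies
\begin{equation}\label{eq:alpha}
\bigl(|m^{-2}-\tau|-\tau-Cr\bigr)|\alpha|\le W^{-7/8}+|\mu(0)|+2|u_1|+|u_2| .
\end{equation}
The first factor is at least $\frac14$. When $\ell=W$ and $u_1=0$ we can say more, because $|3m^{-2}-1|^2=4+12(\im m)^2\ge4+c$. For small $r$, there is then a constant $\vartheta<1$ such that
\begin{equation}\label{eq:contract}
|\omega_1|=|\alpha|/3\le\vartheta\bigl(W^{-7/8}+|\mu(0)|+|u_2|\bigr).
\end{equation}
Let a subscript $+$ denote quantities for the next arc $\Lambda_0\cup J$. Applying \eqref{eq:constrace} to the path through $R_W(0,0)$ gives $\mu_+(0)=\alpha/3+O(W^{-7/8})$. Thus $|\mu_+(0)|\le\vartheta|\mu(0)|+CW^{-7/8}$, with $C$ independent of $C_*$. This closes the induction when $C_*\ge C/(1-\vartheta)$. The exceptional probabilities add up over at most $n$ steps.

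\smallskip
\emph{Step 4: conclusion.} By \eqref{eq:induct}, the path $\alpha=\omega_1=\omega_2=0$ has $|\sigma_0|\le CW^{-7/8}$. For this path, \eqref{eq:constrace} gives the trace bounds in (i), while \eqref{eq:star} and \eqref{eq:consiso} give (ii). Let $e$ be a fixed real unit vector supported in $J$. Then $e^\T\wh R_0e=m$ and $e^\T\wh R_0v=0$, so \eqref{eq:consiso} gives
\[
|e^\T\wh R_\ell e-m|\le C\Psi,\qquad|e^\T\wh R_\ell v|\le C\Psi Y_v^{1/2}.
\]
The same bounds hold for $e$ supported in $I_0$ and remote $v$: apply \eqref{eq:consiso} once while $I_0$ is revealed and once while $J$ is revealed. Coordinate vectors and normalized indicators of blocks now give the rest of (i) and the second bound in (iii).

For the first bound in (iii), put
\[
F(u):=v^\T R_0(u,0)w,\qquad\mathsf o:=\sup_{|u|\le r_1}|F(u)-F(0)|,\qquad\cY:=(Y^0_vY^0_w)^{1/2}.
\]
Applying \eqref{eq:consiso} to the paths of Step 3 gives, w.o.p.,
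\begin{equation}\label{eq:subord}
v^\T R_\ell(u_1,u_2)w=F(\omega_1)+O(\Psi\cY).
\end{equation}
Both main terms are $C\cY$-Lipschitz in $(u_1,u_2)$, so a union bound over a $W^{-1}$-net makes \eqref{eq:subord} uniform. The Schwarz lemma gives $|F(\omega)-F(0)|\le\mathsf o|\omega|/r_1$. Since $F_+(u)=v^\T R_W(0,u)w$, we conclude from \eqref{eq:contract} that
\[
\mathsf o_+\le(\vartheta+CW^{-7/8})\,\mathsf o+C\Psi\cY .
\]
For remote $v$ and $w$, iterate this inequality over the last $q$ blocks of $\Lambda_0$. The initial oscillation is $O(\cY)$, and by (ii) $\cY$ changes by a factor $1+O(q\Psi)$ in total. Hence $\mathsf o\le C\Psi\cY$ for the arc $\Lambda_0$.

If $u_1=u_2=u$ and $|u|\le r_1/10$, then $|\omega_1|\le r_1$ by \eqref{eq:alpha}. So \eqref{eq:subord} gives $v^\T R_\ell(u,u)w=F(0)+O(\Psi\cY)$ on this disc. The first two derivatives of the left side at $u=0$ are $g_v^\T g_w$ and $2g_v^\T\sR g_w$. Cauchy's estimate completes the proof.
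\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:close}]
We may assume that $k_0$ exceeds a large constant. Put $\sR_k=PR_kP$. We follow $\sigma_k$ together with
\[
b_k:=s+s^2\Tr\sR_k^2 .
\]
The first index is $k_1=W+k_0$. The matrix $R_{k_1}$ arises from $R^{\Lambda^*}$ by adding self-energy $msk_0$ on $I_0$. By Lemma \ref{lem:law}(i) at both ends and \eqref{eq:ward2}, w.o.p.
\[
|\sigma_{k_1}|\le CW^{-7/8},\qquad|b_{k_1}/s-1|\le2+o(1).
\]
Since $|m^2-1|\ge c$, we have $|1-m^2\tau|-2\tau\ge c$ for $0\le\tau\le\frac13$. Therefore $b_k^*:=b_{k_1}/(1-m^2b_{k_1}(k_1-k))$ satisfies
\[
|b_k^*|\le Cs,\qquad b_{k-1}^*=b_k^*+m^2(b_k^*)^2+O(s^3).
\]
Put $\delta_k:=b_k-b_k^*$. Stop when $|\sigma_k|>k^{-2/3}$, when $|\delta_k|>k^{-6/5}$, or when $\Omega$ fails. The last event has probability at most $Ce^{-ck_0}$.

Before stopping we have $\beta=C/k$. For $i\ge2$, this gives $\|(s\sR_k)^i\|_1\le\beta^{i-1}$ and $\|(s\sR_k)^i\|_\HS\le\beta^{i-1/2}$. Lemma \ref{lem:row} with $M=sP^\sharp$ yields
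\begin{equation}\label{eq:sigmarec}
\sigma_{k-1}=\sigma_k+m^2b_k\sigma_k+\Delta_k^\circ,\qquad|\E_y\Delta_k^\circ|\le Ck^{-2},\qquad\E_y|\Delta_k^\circ|^2\le Ck^{-3}.
\end{equation}
By \eqref{eq:schur},
\[
b_{k-1}=\bigl(s+s^2\Tr\wt\sR_k^2\bigr)+2\theta s^2h^\T\wt\sR_k^3h+\theta^2\bigl(s+s\,h^\T\wt\sR_k^2h\bigr)^2 .
\]
The first term equals $b_k-2m\Tr(s\sR_k)^3+O(k^{-3})$. On $\Omega$, the difference $\theta-m$ is $O(k^{-1/2})$ in every $L^p$. By the Hanson--Wright inequality, the other two terms equal $2m\Tr(s\sR_k)^3$ and $m^2b_k^2$, up to errors $O(k^{-5/2})$ in $L^1$. Hence
\begin{equation}\label{eq:brec}
b_{k-1}=b_k+m^2b_k^2+\mathcal E_k,\qquad\E_y|\mathcal E_k|\mathbf 1_\Omega\le Ck^{-5/2}.
\end{equation}

Set $\Delta^\circ_k$ and $\mathcal E_k$ to zero off $\Omega$ and after stopping. The H\'ajek--R\'enyi--Chow inequality \cite{Chow} states that $\P(\max_ic_i|S_i|\ge1)\le\sum_ic_i^2\,\E|S_i-S_{i-1}|^2$ for a martingale with $S_0=0$ and nonincreasing weights $c_i>0$. Apply it to the centered $\Delta_k^\circ$ with weights $k^{3/4}$, and apply Markov's inequality to $\sum_kk^{5/4}|\mathcal E_k|$. With probability at least $1-Ck_0^{-1/4}$ we get, for all $k$,
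\[
\Bigl|\sum_{k'>k}\Delta_{k'}^\circ\Bigr|\le Ck^{-3/4},\qquad\sum_{k'>k}|\mathcal E_{k'}|\le k^{-5/4}.
\]
Put $\gamma_k:=C(s+k^{-6/5})$. Up to and including the stopping index, \eqref{eq:sigmarec} and \eqref{eq:brec} give
\[
|\sigma_k|\le Ck^{-3/4}+\sum_{k'>k}\gamma_{k'}|\sigma_{k'}|,\qquad|\delta_k|\le Ck^{-5/4}+\sum_{k'>k}\gamma_{k'}|\delta_{k'}| .
\]
Since $\sum_k\gamma_k\le C$, Gronwall's inequality yields $|\sigma_k|\le Ck^{-3/4}$ and $|\delta_k|\le Ck^{-5/4}$. For large $k_0$, neither threshold is reached.

Finally, put $Y^*=Y_v(\Lambda^*)$. The passage from $R^{\Lambda^*}$ to $R_{k_1}$ changes $v^\T Rv$ by $O(sk_0Y^*)$. Stop also when the total change exceeds $Y^*$. Until then $Y_v\le2Y^*$, so for $M=vv^\T$ we have $\|K\|_1\le CY^*/k$ by \eqref{eq:ward2}. By Lemma \ref{lem:row}, the increments have conditional means $O(k^{-5/3}Y^*)$ and second moments $O(k^{-2}(Y^*)^2)$. By Doob's inequality, the new stopping rule is triggered with probability at most $C/k_0$.
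\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Write $\rho=\rho_{\rm sc}(E)$, $G=(H-z)^{-1}$ and $m_N=N^{-1}\Tr G$. For $\im\sz>0$, put $f_\sz(x):=\im(x-\sz)^{-1}$. At $z=E+\sz/N$ we have $\xi_N(f_\sz)=\im m_N$.

The law of $H$ is invariant under rotation by one block. Hence, for every union $\mathcal B$ of blocks,
\begin{equation}\label{eq:rot}
\E\,\frac{\Tr P_{\mathcal B}\im G}{\Tr\im G}=\frac{|\mathcal B|}N .
\end{equation}
In particular, $\|GP^\sharp\|_\HS^2=U\im m_N/(s\eta)$ for a random variable $U\ge0$ with $\E U=1$. The resolvent identity $G-R^\sharp=-G\Sigma^\sharp R^\sharp$ then gives, for any $\cC\subseteq\ZN$,
\begin{equation}\label{eq:last}
\bigl|N^{-1}\Tr P_\cC(G-R^\sharp)\bigr|\le\frac{sk_0}N\Bigl(\frac{U\im m_N}{s\eta}\Bigr)^{1/2}\|P^\sharp R^\sharp P_\cC\|_\HS .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}: sufficiency]
Assume that $N/W^2\to\infty$, and put
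\[
\kappa:=\min\{N/W^2,\ \log^3N\}^{1/2}\to\infty,\qquad j:=\lceil\kappa W\rceil .
\]
Partition $\ZN$ into arcs $\Lambda_1,\dots,\Lambda_{\mathsf r}$, each with between $\kappa^{3/2}W$ and $3\kappa^{3/2}W$ blocks. Then $\max_i|\Lambda_i|/N\to0$. By \eqref{eq:W}, $\kappa^{3/2}\le W^{9/40}$, so Lemma \ref{lem:dos} applies to every $\Lambda_i$ with $\varepsilon\to0$. Let $\cC_i$ be $\Lambda_i$ without its first and last $2j$ blocks. The sets $\cC_i$ cover all but $O(\kappa^{-1/2}N)$ sites.

The eigenvalues of $H_{\Lambda_i}-\Sigma^{\Lambda_i}$ lie in the closed lower half-plane. Hence there are independent finite random measures $\nu_i$ on $\R$, each a sum of Cauchy laws and point masses, such that
\[
\int\frac{\nu_i(\rd x)}{x-\sz}=\frac1N\Tr R^{\Lambda_i}(E+\sz/N),\qquad\im\sz>0 .
\]
Put $\nu:=\sum_i\nu_i$. By Lemma \ref{lem:dos}, for each fixed $\sz$,
\begin{equation}\label{eq:mean}
\E\nu(f_\sz)\to\im m=\rho\int f_\sz\,\rd x,\qquad\max_i\E\nu_i(f_\sz)\to0 .
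\end{equation}

\emph{Step 1: comparison.} We show that for each fixed $\sz$,
\begin{equation}\label{eq:close}
\xi_N(f_\sz)-\nu(f_\sz)\to0\quad\text{in probability.}
\end{equation}
Let $z=E+\sz/N$. We use the notation of Lemma \ref{lem:comp} for each pair $(\Lambda_i,\cC_i)$, and put
\[
\mathcal R:=\sum_i\bigl|N^{-1}\Tr P_{\cC_i}G-X^{\Lambda_i}\bigr| .
\]
We claim that $\mathcal R\le o_\P(1)(1+\sqrt{\im m_N})$. By passing to subsequences, it suffices to treat two cases.

Suppose first that $N/W^2\ge\log^3N$. Then $\kappa=\log^{3/2}N$, and Lemma \ref{lem:comp}(a) gives $T^{\Lambda_i}\le N^{-6}$ w.o.p. For $x\in\Lambda_i$,
\[
(H-z)R^{\Lambda_i}e_x-e_x=(\Sigma^{\Lambda_i}+H_{\Lambda_i^c\Lambda_i})R^{\Lambda_i}e_x .
\]
The right side involves $R^{\Lambda_i}e_x$ only on the two end blocks. Since $\|G\|\le\eta^{-1}$, we get $\mathcal R\le C\eta^{-1}\sum_i(T^{\Lambda_i})^{1/2}=O(N^{-1})$ w.o.p.

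Suppose next that $N/W^2<\log^3N$. Then $\mathsf r\le\kappa^{1/2}$ and $\log N\le3\log W$, so $k_0:=\lceil\kappa^4\rceil$ is at most $W^{1/8}$. We have $\mathsf r(e^{-c\kappa}+k_0^{-1/4})\to0$. Hence, with probability tending to one, the conclusion of Lemma \ref{lem:comp}(b) holds for all $i$. Each $i$ has its own matrix $R^\sharp$ and its own variable $U_i$. The right side of \eqref{eq:last} equals $(k_0T^\sharp U_i\im m_N/(N\eta\im m))^{1/2}$. Therefore
\[
\mathcal R\le C_\sz\sqrt{k_0}\,e^{-c\kappa}\sum_i\bigl(1+\sqrt{U_i\im m_N}\bigr).
\]
Since $\E\sum_i\sqrt{U_i}\le\mathsf r$, the claim follows in this case too.

By \eqref{eq:rot}, the sites outside $\bigcup_i\cC_i$ carry a share $o_\P(1)$ of $\im m_N$. By Lemma \ref{lem:dos}, they contribute $o_\P(1)$ to $\nu(f_\sz)$. Altogether,
\[
(1-o_\P(1))\im m_N=\nu(f_\sz)+o_\P(1)\bigl(1+\sqrt{\im m_N}\bigr).
\]
The variables $\nu(f_\sz)$ are tight by \eqref{eq:mean}. Hence so are the variables $\im m_N$, and \eqref{eq:close} follows.

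\smallskip
\emph{Step 2: a variance bound.} Let $f(x):=f_\ii(x)=(1+x^2)^{-1}$ and $R=R^{\Lambda_i}(E+\ii/N)$. We have $2f(x)^2=f(x)-\re(x-\ii)^{-2}$. By \eqref{eq:ward},
\[
2\Tr(\im R)^2=\Tr R^*R-\re\Tr R^2\le N\im\Tr R-\re\Tr R^2=2N^2\nu_i(f^2).
\]
Since $\nu_i(f)=N^{-1}\Tr\im R$, independence and Lemma \ref{lem:dos} give
\begin{equation}\label{eq:varbound}
\Var\nu(f)\le\sum_i\E\nu_i(f)^2\le\E\nu(f^2)+C\sum_i\Bigl(\frac{|\Lambda_i|^2}{N^2}+\varepsilon\frac{|\Lambda_i|}N\Bigr)=\E\nu(f^2)+o(1).
\end{equation}

\smallskip
\emph{Step 3: the limit.} View $f\xi_N$ and $f\nu$ as finite measures on the circle $\R\cup\{\infty\}$. Their masses are tight, so they have joint subsequential limits in law. The functions $f_\sz/f$ are the Poisson kernels of this circle, and span a dense subspace of its continuous functions. By \eqref{eq:close}, the two limits coincide. By \eqref{eq:mean}, $f\,\E\nu$ converges weakly to $\rho f\,\rd x$. By \eqref{eq:varbound}, the masses $\nu(f)$ are bounded in $L^2$. So the common limit has mean $\rho f\,\rd x$ and no mass at infinity. We write it as $f\xi$. Fatou's lemma and \eqref{eq:varbound} give
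\begin{equation}\label{eq:limit}
\E\xi=\rho\,\rd x,\qquad\Var\xi(f)\le\E\xi(f^2).
\end{equation}

As a vague limit of $\xi_N$, the measure $\xi$ is a point process. It is also a limit of sums of independent, uniformly negligible random measures. Such a limit is infinitely divisible \cite[Chapters 3 and 4]{Kal}. That is, there are a measure $\alpha$ on $\R$ and a measure $\Pi$ on nonzero measures such that
\[
-\log\E e^{-\xi(g)}=\alpha(g)+\int\bigl(1-e^{-\mathfrak p(g)}\bigr)\,\Pi(\rd\mathfrak p),\qquad g\ge0 .
\]
Let $A$ be an interval with $\rho|A|<1$. Then $\xi(A)$ is integer valued and vanishes with positive probability. So $\alpha(A)=0$, and $\mathfrak p(A)$ is an integer for $\Pi$-almost every $\mathfrak p$. Using all such intervals with rational endpoints, we see that $\alpha=0$ and that $\Pi$ is carried by point configurations. The inequality in \eqref{eq:limit} now reads
\[
\int\bigl(\mathfrak p(f)^2-\mathfrak p(f^2)\bigr)\,\Pi(\rd\mathfrak p)\le0 .
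\]
Since $f>0$, the integrand is zero for a single point and positive for every other configuration. Thus $\Pi$ is carried by single points, and $\xi$ is $\mathrm{PPP}(\rho\,\rd x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: necessity]
If $W^2/N\not\to0$, pass to a subsequence with $N\le C_0W^2$. Constants may now depend on $C_0$. We show that the spectrum is more rigid than a Poisson process:
\begin{equation}\label{eq:rigid}
\lim_{L\to\infty}\limsup_{N\to\infty}\P\bigl(|m_N(E+\ii L/N)-m|>L^{-2/3}\bigr)=0 .
\end{equation}
This suffices. Indeed, suppose that $\xi_N\Rightarrow\xi=\mathrm{PPP}(\rho\,\rd x)$. The integral of $f_{\ii L}$ is lower semicontinuous in the vague topology, so \eqref{eq:rigid} gives $\P(\xi(f_{\ii L})>\pi\rho+L^{-2/3})\to0$. But $\xi(f_{\ii L})$ is asymptotically normal with mean $\pi\rho$ and variance $\pi\rho/(2L)$, so this probability tends to $\frac12$.

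Fix a large $L$ and let $z=E+\ii L/N$. Reveal an arc $\Lambda^*$ of $n-1$ blocks from left to right. Let $\mathcal A_t$ be the set of remote sites at time $t$. Put $\Gamma_t:=N^{-1}\sum_{x\in\mathcal A_t}\|g_x\|^2$. Lemma \ref{lem:dos} and \eqref{eq:ward} give
\[
\E\|R_t\|_\HS^2\le CN^2/L,\qquad\E(\Tr\im R_t)^2\le CN^2 .
\]
For $x,x'\in\mathcal A_t$, \eqref{eq:drift} and \eqref{eq:var2} show that the increment of $|R_{xx'}|^2$ has conditional mean at least
\[
s^2\|g_x\|^2\|g_{x'}\|^2-Cs^2W^{-1/4}\bigl(Y_xY_{x'}+|R_{xx'}|^2\bigr).
\]
Summing over $x,x',t$ and using $Ns^2\le C$, we obtain
\begin{equation}\label{eq:Gamma}
s^2\sum_t\E\Gamma_t^2\le C/L+o(1).
\end{equation}

By \eqref{eq:young}, w.o.p.
\[
N^{-1}\Tr(R^{\Lambda^*}-m)=\sum_tN^{-1}\sum_{x\in\mathcal A_t}\Delta_{xx}+O(W^{-1/4}).
\]
By \eqref{eq:drift}, the conditional means of the terms sum to $o(1)$ in $L^1$. For their variances, use Lemma \ref{lem:row} with $M=N^{-1}P_{\mathcal A_t}$. Here $\|K\|_1\le s\Gamma_t$, and by \eqref{eq:ward}
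\begin{equation}\label{eq:Knorm}
\|K\|\le sN^{-1}\|RP\|^2\le s\|\sR\|/L .
\end{equation}
So the $t$-th conditional variance is at most $Cs^2(\Gamma_t/L+s\Gamma_t^2)$. By \eqref{eq:Gamma} and Cauchy--Schwarz, the total variance is at most $CL^{-3/2}+o(1)$.

Now close the ring with $k_0=\lceil L^{1/4}\rceil$. The passage to $R_{k_1}$ changes the normalized trace by $o_\P(1)$. Follow $N^{-1}\Tr(R_k-m)$ until its modulus exceeds $1$ or an estimate of Lemma \ref{lem:close} fails. For $M=N^{-1}\mathrm{Id}$ we have $p=0$ and $\|K\|_1\le sN^{-1}\|PR_k\|_\HS^2$. The Ward identity gives
\begin{equation}\label{eq:twoward}
\|PR_k\|_\HS^2\le\min\Bigl\{\frac{\im\Tr PR_k}\eta,\ \frac{\im\Tr R_k}{sk\im m}\Bigr\}\le\frac{CN}{s(k+L)} .
\end{equation}
Thus $\mathsf n\le C/(k+L)$, and $\|K\|\le C/(kL)$ as in \eqref{eq:Knorm}. By Lemma \ref{lem:row}, the conditional means and variances sum to at most
\[
C\sum_{k\ge1}\frac{k^{-3/4}}{k+L}\le CL^{-3/4}\qquad\text{and}\qquad C\sum_{k\ge1}\frac1{Lk(k+L)}\le\frac{C\log L}{L^2},
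\]
respectively. By Doob's inequality, $|N^{-1}\Tr R^\sharp-m|\le\frac12L^{-2/3}$ outside an event whose probability vanishes as $N\to\infty$ and then $L\to\infty$. Finally, \eqref{eq:last} and \eqref{eq:twoward} give
\[
|m_N-N^{-1}\Tr R^\sharp|\le Ck_0L^{-1}\sqrt{U\im m_N}\le CL^{-3/4}\sqrt{U\im m_N}.
\]
We have $U\le L^{1/12}$ with probability at least $1-L^{-1/12}$. On that event, the last inequality gives first $\im m_N\le C$ and then \eqref{eq:rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
We use three results of \cite{FZ} for the Gaussian model.
\begin{enumerate}
\item The Poisson limit holds if $W^2\log N/N\to0$.
\item $\rho_W(E)\to\rho_{\rm sc}(E)$ as $W\to\infty$, and $\inf_W\rho_W(E)>0$.
\item The $k$-th factorial moment of the number of eigenvalues in an interval $A$ is at most $(CN|A|)^k$. This is deduced there from \cite{PSSS}.
\end{enumerate}
Along a subsequence with $W<(\log N)^{10}$, we have $W^2\log N/N\to0$ and (1) applies. Along a subsequence satisfying \eqref{eq:W}, the equivalence follows from Theorem \ref{thm:main} and (2). By (2) and (3), the rescaled counts have bounded moments of all orders. So convergence in law implies vague convergence of the correlation functions.
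\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Put $j=\lceil C_1W\log N\rceil$ with $C_1$ large. We may assume $4j+1<n$, since otherwise the claim is trivial. Let $\Lambda_x$ be the arc of $4j+1$ blocks centered at the block of $x$. Let $\eta=N^{-8}$, and let $z=E+\ii\eta$ with $E$ in an $\eta$-net of $\mathcal K$ of size $O(N^8)$. Write $R=R^{\Lambda_x}(z)$. Apply Lemma \ref{lem:comp}(a) with $\cC=\{x\}$. With probability $1-O(N^{-1})$, for all $x$ and $z$, the vector $Re_x$ has norm at most $N^{-2}$ on the end blocks of $\Lambda_x$.

Let $H\phi=\lambda\phi$ with $\|\phi\|=1$ and $\lambda\in\mathcal K$. Choose $z$ with $|\lambda-z|\le2\eta$. On $\Lambda_x$ we have
\[
R^{-1}\phi=(\lambda-z)\phi-\Sigma^{\Lambda_x}\phi-H_{\Lambda_x\Lambda_x^c}\phi ,
\]
and the last two terms are supported on the end blocks. By \eqref{eq:ward},
\[
|\phi(x)|\le2\eta\|Re_x\|+CN^{-2}\le2(\eta\im R_{xx})^{1/2}+CN^{-2}.
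\]
So $|\phi(x)|>1/N$ forces $\im R_{xx}\ge N^6/16$. For fixed $x$ and $z$, this has probability $O(N^{-6})$ by Lemma \ref{lem:dos}. Disjoint arcs are independent. The probability that it occurs, for some $z$, at two sites with disjoint arcs is therefore $O(N^8\cdot N^2\cdot N^{-12})$. Outside this event, any two sites where $|\phi|>1/N$ are within distance $CjW$ of each other.
\end{proof}

\section{Open problems}\label{sec:open}
\begin{enumerate}
\item \textbf{Very small bandwidths.} For Bernoulli entries, Theorem \ref{thm:main} and Remark \ref{rem:log} leave a gap between $W\asymp\log N$ and $W=(\log N)^{10}$. For laws with a bounded density, we expect that no lower bound on $W$ is needed, but we have this only in the Gaussian case.
\item \textbf{Other profiles and symmetry classes.} Our proof covers the real symmetric block model. The block structure is essential to our proofs of the norm bound and the contraction in Lemma \ref{lem:law}. For complex Hermitian entries, $R$ is no longer symmetric, and the variance bound \eqref{eq:var} needs a substitute.
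\item \textbf{Universality at the threshold.} When $N/W^2\to\tau\in(0,\infty)$, we exclude the Poisson limit but do not identify the limit. It should be a real analogue of the process of \cite{GR}, independent of the entry law.
\end{enumerate}

\end{document}
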